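\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}

\begin{document}

\title[Asymptotic Efficiency with non-Gaussian noise]{Asymptotic Efficiency for Fractional and Multifractal Models with non-Gaussian noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

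\begin{abstract}
We prove the Local Asymptotic Normality property for a latent fractional Gaussian process observed through a noise that may be non-Gaussian, irregular, or a nonlinear function of the signal. The proof uses neither a Markov property nor a Gaussian approximation of the data. We draw three consequences. First, the exact maximum likelihood estimator is asymptotically normal and efficient for a fractional Brownian motion sampled at unit frequency in i.i.d.\ noise of any law with a moment of positive order, and for the long-memory stochastic volatility model driven by fractional Gaussian noise. Second, for high-frequency observations with a noise density of order $x^{\alpha-1}$ at the edge of its support, $0<\alpha<2$, the optimal rate for the Hurst index is $n^{-1/(2+2\alpha H)}$ rather than $n^{-1/(2+4H)}$, and we build an efficient estimator. Third, for the multifractal random walk we estimate the intermittency efficiently in the whole subcritical range, and we give a locally most powerful test against rough volatility, with detection boundary $H\asymp n^{-1/2}$.
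\end{abstract}

\maketitle

\noindent\textbf{Mathematics Subject Classification (2020)}: 62F12, 62M09, 62B15, 60G22, 60G57.

\noindent\textbf{Keywords}: Fractional Brownian motion; LAN property; Irregular noise; Multifractal random walk; Rough volatility; Conditional central limit theorem.

\section{Introduction}

We study how precisely the parameters of a fractional process can be recovered when it is observed through a non-Gaussian noise. The basic example is
\begin{equation}\label{eq:intro}
Y_i=\mu+\sigma W^H_{i\Delta_n}+\varepsilon_i,\qquad i=1,\dots,n.
\end{equation}
Here $W^H$ is a fractional Brownian motion, the $\varepsilon_i$ are i.i.d.\ with a known law, and $\mu$ is an unknown level. We also consider prices whose log-volatility is a fractional or log-correlated process. The noise is then a nonlinear function of the signal.

Our main result, Theorem~\ref{thm:LAN}, is the Local Asymptotic Normality (LAN) property for a general class of such experiments. It is stated with the exact score and the exact Fisher information, and it has the following consequences.
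\begin{enumerate}[(I)]
\item Let $\Delta_n=1$, and let the noise have \emph{any} law with a finite moment of some positive order. It may be discrete, bounded or heavy-tailed. Then the exact maximum likelihood estimator in \eqref{eq:intro} is asymptotically normal and efficient. The same holds in the long-memory stochastic volatility model.
\item Let $\Delta_n=1/n$, and let the noise density be of order $x^{\alpha-1}$ at an edge of its support, with $0<\alpha<2$. Then for every $H\in(0,1)$ the optimal rate for $H$ is
\[
n^{-1/(2+2\alpha H)},
\]
and an efficient estimator exists. Uniform and exponential noises give $n^{-1/(2+2H)}$.
\item High-frequency prices from a multifractal random walk, which is the case $H=0$ of rough volatility, form a LAN experiment in $H$ and the intermittency. This yields an optimal test of multifractal against rough volatility.
\end{enumerate}

Efficiency for fractional processes is well understood when the data are Gaussian. It goes back to \cite{Dahlhaus}, and \cite{BF} found the non-diagonal rate matrices needed at high frequency. Szymanski and Takabatake \cite{ST}, whose work is our starting point, treated \eqref{eq:intro} with a Gaussian moving average noise and showed that the dependence of the noise changes the rate. Further Gaussian results are in \cite{CK,CM,TYZ}. These proofs all start from the explicit Gaussian likelihood.

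For non-Gaussian data, the known results concern rates or quasi-likelihoods. The rate $n^{-1/(2+4H)}$ is obtained for \eqref{eq:intro} in \cite{GH,Sz}, and for rough volatility in \cite{CHLRS}. For Brownian motion in one-sided noise, \cite{BJR} obtained the optimal rate $n^{-1/3}$ for $\sigma$. This is the exponent in (II) for $H=1/2$ and $\alpha=1$. The long-memory stochastic volatility model is usually fitted by a Whittle quasi-likelihood \cite{BCL}, although simulations favour the exact likelihood \cite{SLY}.

The boundary $H=0$ matters in finance. After \cite{GJR}, empirical work found values of $H$ very close to zero \cite{FTW,WMB}, whereas the theory of \cite{CHLRS} keeps $H$ away from zero. The limit model is the multifractal random walk of \cite{BDM}. Moment estimators for it are given in \cite{BKM,WMB}, and a test of $H=0$ is proposed in \cite{ZBM}. We are not aware of a published LAN theorem for any of (I)--(III).

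The likelihood of these models is an integral over the latent path. It is known from \cite{LCY} that LAN survives such a loss of information if the latent score is asymptotically Gaussian \emph{conditionally on the data}. For hidden Markov chains, one controls conditional laws through the forgetting of the filter \cite{BRR}, which is tied to the non-degeneracy of the observations \cite{vH}. This route is closed here, since fractional Gaussian noise is in general neither Markov nor strongly mixing. We prove two facts instead. First, a window of observations can be erased, at a well chosen place, without changing the conditional law of the latent score. Second, the two sides of the window are then nearly independent given the data, although they are strongly dependent a priori. The reason is that they interact through low frequencies, and the data reveal these frequencies.

Section~\ref{sec:model} describes the model. Section~\ref{sec:LAN} states the LAN property and the lower bounds, and Section~\ref{sec:est} constructs the estimators. The proofs are in the appendices.

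\section{Notation and Statistical Model}\label{sec:model}

\subsection{Statistical Model}
Let $\Theta=[H_-,H_+]\times[\gamma_-,\gamma_+]\subset(-\frac12,1)\times(0,\infty)$ have non-empty interior. For $\theta=(H,\gamma)\in\Theta$, the signal $X$ is the centred Gaussian random distribution on $\R$, defined up to an additive constant, such that
\begin{equation}\label{eq:cov}
\Var X(\varphi)=\gamma^2\iint\varphi(t)\varphi(t')\frac{1-|t-t'|^{2H}}{2H}\,\dd t\,\dd t'\qquad\text{when }\int\varphi=0.
\end{equation}
For $H>0$ we have $X=\gamma H^{-1/2}W^H$. For $H=0$ the kernel is $-\log|t-t'|$. For $H<0$, the averages of $X$ over consecutive intervals are a fractional Gaussian noise of index $H+1$.

We decompose $X$ into scales, as is usual for continuous cascades. Fix an even function $\psi\in C_c^\infty(-\frac12,\frac12)$, non-increasing on $\R_+$, with $\int\psi^2=1$. Put $\mathsf k=\psi*\psi$ and $\psi_{x,s}(t)=\psi((t-x)/s)$. Let $\mathcal W$ be a white noise on $\R\times(0,\infty)$ with intensity $s^{-2}\dd x\,\dd s$. To a weight $w$ we associate the field
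\begin{equation}\label{eq:scales}
\int\sqrt{w(s)}\,\psi_{x,s}\,\mathcal W(\dd x,\dd s).
\end{equation}
The scales in $\dd s$ contribute $w(s)\mathsf k((t-t')/s)\,\dd s/s$ to its covariance. Differentiating in $t$ shows that \eqref{eq:cov} corresponds to
\[
w_\theta(s)=\gamma^2s^{2H}\Big/\int_0^1|\mathsf k'(y)|y^{-2H}\,\dd y .
\]

We call $[i-1,i]$ the $i$-th cell, and $\bar X_i$ is the average of $X$ over it. The observations are the vectors of $\R^p$
\begin{equation}\label{eq:obs}
Y_i=\bar X_i\one+\xi_i,\qquad \xi_i=F_{\theta}\big((X(i-1+t)-\bar X_i)_{0<t<1},\,U_i\big),\qquad i=1,\dots,N.
\end{equation}
The $U_i$ are i.i.d.\ and independent of $X$, and $F_\theta$ is measurable. Both $p$ and $F_\theta$ may change with $N$. As in \cite{ST} we work with increments, so $\PP^N_\theta$ is the law of $(Y_1,\dots,Y_N)$ modulo a common additive constant.

Our first assumption says that one cell locates the signal within a bounded error.

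\begin{assumption}\label{as:loc}
There is a measurable $z=z_N:\R^p\to\R$ such that $z(y+c\one)=z(y)+c$ and $\sup_{N,\theta}\E_\theta[z(\xi_1)^2]<\infty$.
\end{assumption}

We write $R_i=z(\xi_i)$ and $Z_i=z(Y_i)=\bar X_i+R_i$.

The second assumption says that one cell does not locate the signal exactly. To cover degenerate noises, we allow a small part of the signal to count as noise. Let $\phi_1,\dots,\phi_q\in C_c^\infty(0,1)$, where $q=0$ is allowed, and let $\phi_{ij}=\phi_j(\cdot-i+1)$. We have $\sum_{i,j}(\int\varphi\phi_{ij})^2\le C\int|\hat\varphi(\lambda)|^2(1+\lambda^2)^{-2}\dd\lambda$. This is at most $\Var X(\varphi)$ once the $\phi_j$ are multiplied by a small constant, which we assume. We can then write
\begin{equation}\label{eq:bumps}
X=X^\circ+\sum_{i,j}G_{ij}\phi_{ij},
\end{equation}
with i.i.d.\ standard Gaussian $G_{ij}$ independent of $X^\circ$. Let $Q_i$ be the conditional law of $Y_i-\bar X_i^\circ\one$ given $X^\circ$. For a measure $\rho$ on $\R^p$, let $\rho^c$ be its translate by $c\one$.

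\begin{assumption}\label{as:overlap}
For some choice of the $\phi_j$ and all $M,\eta>0$, there are $K<\infty$ and probability measures $\rho=\rho_N$ such that, for large $N$ and all $\theta$,
\[
\PP_\theta\Big[\sup_{|c|\le M}(\rho^c-KQ_1)_+(\R^p)>\eta\Big]\le\eta .
\]
\end{assumption}

The third assumption says that very fine scales carry little information. Let $\PP^N_{\theta,\theta',r}$ be the law of the data when the noise function is $F_\theta$ and the weight is $w_\theta$ on $(0,r]$ and $w_{\theta'}$ on $(r,\infty)$. We call this the hybrid weight. Let $\mathfrak h$ be the Hellinger distance.

\begin{assumption}\label{as:fine}
There are $r_0>0$ and a function $\omega$ with $\omega(0+)=0$ such that, for all $N$, $r\le r_0$ and $|\theta'-\theta|\le r_0$,
\[
\mathfrak h(\PP^N_{\theta'},\PP^N_{\theta,\theta',r})\le\omega(r)\sqrt N\,|\theta'-\theta| .
\]
\end{assumption}

\subsection{Three models}\label{sec:three}
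In each model the parameter is $\vartheta=(H,\sigma)$, and the noise is independent of the signal. Appendix~\ref{app:models} reduces all three to \eqref{eq:obs}.

\smallskip
\noindent\textbf{Model I.} Let the $\varepsilon_i$ be i.i.d.\ with $\E|\varepsilon_1|^\delta<\infty$ for some $\delta>0$. We observe either \eqref{eq:intro} with $\Delta_n=1$ and $H\in(0,1)$, or
\begin{equation}\label{eq:LMSV}
Y_i=\mu+\sigma(W^H_i-W^H_{i-1})+\varepsilon_i,\qquad H\in(\tfrac12,1).
\end{equation}
Equation \eqref{eq:LMSV} describes the log-squared returns in the long-memory stochastic volatility model with symmetric innovations.

\smallskip
\noindent\textbf{Model II.} We observe \eqref{eq:intro} with $\Delta_n=1/n$ and $H\in(0,1)$. The noise has a finite fourth moment. Its density $f$ is positive and $C^2$ on an interval $(0,x_+)$, with $x_+\le\infty$, and vanishes elsewhere. With $\varrho(x)=\min(x,x_+-x,1)$ and some $\alpha\in(0,2)$, we assume
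\begin{equation}\label{eq:edge}
\varrho|f'|+\varrho^2|f''|\le Cf,\qquad f\le C\varrho^{\alpha-1},\qquad\liminf_{x\downarrow0}x^{1-\alpha}f(x)>0 .
\end{equation}
This covers the uniform and exponential laws ($\alpha=1$), the Gamma$(\alpha)$ laws, and the Beta$(\alpha,\alpha')$ laws with $\alpha'\ge\alpha$.

\smallskip
\noindent\textbf{Model III.} We observe the log-price $S_t=e^{\mu}B_{\mathsf M[0,t]}$ at times $i\Delta_n$, $i\le n$, where $B$ is a Brownian motion. Here $\mathsf M(\dd t)=e^{X(t)}\dd t$, and $X$ is given by \eqref{eq:cov} with $\gamma=\sigma$ and $0\le H<\frac12$. For $H=0$, $\mathsf M$ is the Gaussian multiplicative chaos of $X$, and the intermittency $\sigma^2$ is any value in the subcritical range $(0,2)$. Up to the level, this is the model of \cite{WMB} below its correlation length. The signs of the returns are independent of everything else, so we keep the log-squared returns, modulo a constant.

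\subsection{Notation}
\begin{itemize}
\item For an interval $I$, $\cX_I$ is the $\sigma$-field generated by the $X(\varphi)$ with $\int\varphi=0$ and $\varphi$ supported in $I$. Adding the $U_i$ of the cells in $I$ gives $\cF_I$.
\item For a union of cells $E$, $\cY_E$ is generated by the $Y_i$ of these cells, modulo a common constant. We put $\cY=\cY_{[0,N]}$.
\item $\|\cdot\|_q$ is the $L^q(\PP)$ norm, and $\|\cdot\|_{\mathrm{HS}}$ is the Hilbert--Schmidt norm.
\item Constants hidden in $\lesssim$ are uniform in $N$ and $\theta$. The letter $\delta$ denotes a small positive constant that may change from line to line.
\end{itemize}

\section{Local Asymptotic Normality}\label{sec:LAN}

\subsection{Local Asymptotic Normality Property}
We say that $\widetilde\theta_N$ is $\sqrt N$-consistent if $\sqrt N(\widetilde\theta_N-\theta)$ is asymptotically bounded in $\PP_\theta^N$-probability, uniformly on $\Theta$.

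\begin{theorem}\label{thm:LAN}
Under Assumptions~\ref{as:loc}--\ref{as:fine}, the family $(\PP_\theta^N)$ is differentiable in quadratic mean on $\Theta$. Let $\sqrt N\zeta_N(\theta)$ be its score and $N\cI_N(\theta)$ its Fisher information.
\begin{enumerate}[(1)]
\item The matrices $\cI_N(\theta)$ are uniformly bounded. For all $\theta_N\in\Theta$ and bounded $u_N$ with $\theta_N+u_N/\sqrt N\in\Theta$,
\begin{equation}\label{eq:LAN}
\log\frac{\dd\PP^N_{\theta_N+u_N/\sqrt N}}{\dd\PP^N_{\theta_N}}=u_N^\top\zeta_N(\theta_N)-\frac12u_N^\top\cI_N(\theta_N)u_N+o_{\PP^N_{\theta_N}}(1).
\end{equation}
Moreover, $\zeta_N(\theta_N)$ converges in law to $\mathcal N(0,\cI)$ along every subsequence on which $\cI_N(\theta_N)\to\cI$.
\item If a $\sqrt N$-consistent estimator exists, the eigenvalues of $\cI_N(\theta)$ are bounded away from zero for large $N$, uniformly on $\Theta$.
\item If $F_\theta$ does not depend on $N$ and $H<\frac12$, then $\cI_N(\theta)$ converges.
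\end{enumerate}
The same conclusions hold if some coordinates of $Y_N$ are discarded.
\end{theorem}

The proof is in Appendix~\ref{app:LAN}. Its core is the conditional central limit theorem of Appendix~\ref{app:CLT}. The estimators required in (2) are built in Section~\ref{sec:est} and Appendix~\ref{app:I}.

\subsection{Choice of Rate Matrices}
For the models of Section~\ref{sec:three}, we use triangular rate matrices as in \cite{BF,ST}:
\[
\Phi_n=\frac1{\sqrt{r_n}}\begin{pmatrix}1&0\\\sigma a_n&\sigma\end{pmatrix},\qquad
\begin{array}{l|c|c}
&r_n&a_n\\\hline
\text{Model I}&n&0\\
\text{Model II}&n^{1/(1+\alpha H)}&\log r_n\\
\text{Model III},\ \Delta_n=1&n&0\\
\text{Model III},\ \Delta_n=1/n,\ H=0&n&\log n
\end{array}
\]
Let $\dot\ell_n(\vartheta)$ be the exact score, and let $\cJ_n$ be the covariance matrix of $\Phi_n^\top\dot\ell_n(\vartheta)$.

\begin{theorem}\label{thm:models}
In each of the four cases and at every $\vartheta$, the eigenvalues of $\cJ_n$ stay in a compact subset of $(0,\infty)$ for large $n$, and
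\[
\log\frac{\dd\PP^n_{\vartheta+\Phi_nu}}{\dd\PP^n_\vartheta}=u^\top\Phi_n^\top\dot\ell_n-\frac12u^\top\cJ_nu+o_{\PP^n_\vartheta}(1),\qquad\cJ_n^{-1/2}\Phi_n^\top\dot\ell_n\xrightarrow{\ \mathcal L\ }\mathcal N(0,I_2).
\]
Here $u\in\R^2$, with $u_1\ge0$ if $H=0$. The matrices $\cJ_n$ converge to a limit $\cJ$ in Model III, in \eqref{eq:LMSV}, and in Model I with $H<\frac12$.
\end{theorem}

\subsection{Lower Bounds}
Suppose $H>0$. We apply the H\'ajek--Le Cam theorem \cite[Section II.12]{IH} along subsequences on which $\cJ_n$ converges. For every estimator $\widehat\vartheta_n$ and every bounded, continuous, symmetric and quasi-convex loss $L$, this gives
\begin{equation}\label{eq:LAM}
\lim_{c\to\infty}\liminf_{n\to\infty}\sup_{|u|\le c}\E_{\vartheta+\Phi_nu}\,L\big(\cJ_n^{1/2}(\Phi_n^{-1}(\widehat\vartheta_n-\vartheta)-u)\big)\ge\int L\,\dd\mathcal N(0,I_2).
\end{equation}
In particular, $H$ cannot be estimated faster than $r_n^{-1/2}$, nor $\sigma$ faster than $(1+a_n)r_n^{-1/2}$. Nothing is lost by using increments. Indeed, if $\mu$ is uniform on a very long interval, the level of the data is nearly independent of the increments and of $\vartheta$.

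Now consider Model III at $H=0$. If $H=0$ is known, the same theorem gives the lower bound $\sigma^2/(n\cJ_{22})$ for the asymptotic variance of estimators of $\sigma$. Next, take a test of $H=0$ with asymptotic level $a$, locally uniformly in $\sigma$. By the Neyman--Pearson lemma for the local parameters $u$ and $(0,u_2+u_1\cJ_{12}/\cJ_{22})$, its asymptotic power at $\vartheta+\Phi_nu$ is at most
\begin{equation}\label{eq:power}
\PP\big[\mathcal N(0,1)>z_{1-a}-u_1/\sqrt{(\cJ^{-1})_{11}}\,\big],
\end{equation}
where $z_{1-a}$ is the Gaussian quantile. The Hurst index at this alternative is $u_1/\sqrt n$.

\section{Estimation through Quadratic variations}\label{sec:est}

\subsection{Energy levels and rate optimal estimators}
For an integer $\ell$, let
\[
d_{j,\ell}=\frac1\ell\sum_{i=3j\ell+1}^{3j\ell+\ell}(Z_i-2Z_{i+\ell}+Z_{i+2\ell}).
\]
The energy level $\widehat Q_\ell$ is the average of $d_{j,\ell}^2$ over the $j\ge0$ with $3(j+1)\ell<N$. Put $q_\ell(\theta)=\E_\theta\widehat Q_\ell$, and let $\widetilde\theta_N$ minimise
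\[
|\widehat Q_\ell-q_\ell(\theta)|+|\widehat Q_{\ell^2}-q_{\ell^2}(\theta)|
\]
over $\Theta$. Let $e_\ell(\theta)$ be defined like $d_{0,\ell}$, with $R$ in place of $Z$. Here all values of $\theta$ are realised with the same $\mathcal W$ and $U_i$.

\begin{assumption}\label{as:QV}
\begin{enumerate}[(a)]
\item $\sup_{N,\theta}\E_\theta R_1^4<\infty$.
\item Either $H_+<\frac12$, or $R_1$ is unchanged when a linear function is added to $X$.
\item The Lipschitz constant of $\theta\mapsto e_\ell(\theta)\in L^2(\PP)$ is $o(\ell^{H_-})$ as $\ell\to\infty$, uniformly in $N$.
\end{enumerate}
\end{assumption}

\begin{proposition}\label{prop:QV}
Under Assumptions~\ref{as:loc} and \ref{as:QV}, $\widetilde\theta_N$ is $\sqrt N$-consistent for every sufficiently large fixed $\ell$.
\end{proposition}

This applies to Models II and III. In Model I we use empirical characteristic functions instead.

\subsection{Asymptotic Efficiency}
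We use Le Cam's one-step method. Round a $\sqrt N$-consistent estimator to the nearest point $\bar\theta_N$ of a grid in $\Theta$ with mesh of order $N^{-1/2}$, and put
\[
\widehat\theta_N=\bar\theta_N+N^{-1/2}\cI_N(\bar\theta_N)^{-1}\zeta_N(\bar\theta_N).
\]

\begin{proposition}\label{prop:onestep}
Under Assumptions~\ref{as:loc}--\ref{as:fine}, for every sequence $\theta_N\in\Theta$ we have, under $\PP^N_{\theta_N}$,
\[
\sqrt N(\widehat\theta_N-\theta_N)=\cI_N(\theta_N)^{-1}\zeta_N(\theta_N)+o_\PP(1),\qquad\cI_N(\bar\theta_N)=\cI_N(\theta_N)+o_\PP(1).
\]
\end{proposition}

\begin{theorem}\label{thm:eff}
Let $\vartheta$ range over a compact set. In each case of Theorem~\ref{thm:models}, the one-step method yields an estimator $\widehat\vartheta_n$ such that, for all bounded admissible $u_n$ and under $\PP^n_{\vartheta+\Phi_nu_n}$,
\begin{equation}\label{eq:eff}
\cJ_n^{1/2}\big(\Phi_n^{-1}(\widehat\vartheta_n-\vartheta)-u_n\big)\xrightarrow{\ \mathcal L\ }\mathcal N(0,I_2).
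\end{equation}
In Model I, \eqref{eq:eff} also holds for the exact maximum likelihood estimator over any compact rectangle with $\vartheta$ in its interior.
\end{theorem}

The bound \eqref{eq:LAM} is therefore attained. In Model III at $H=0$, the test that rejects when
\[
\sqrt n\,\widehat H_n>z_{1-a}\sqrt{(\cI_n(\bar\theta_n)^{-1})_{11}}
\]
attains \eqref{eq:power} for every $u$. If $H=0$ is known, the one-step correction in $\sigma$ alone attains the variance $\sigma^2/(n\cJ_{22})$.

\begin{remark}\rm
The results have the following limits. The law of the noise is known, and Model III has no leverage. With $\Delta_n=1/n$, Model III is covered only for $H=O(1/\log n)$. We give no closed form for the information, and we prove that it converges only in the cases listed in Theorem~\ref{thm:models}. Convergence is not needed for \eqref{eq:LAM} or \eqref{eq:eff}.
\end{remark}

\begin{thebibliography}{99}
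\bibitem{BDM} E. Bacry, J. Delour and J.-F. Muzy. Multifractal random walk. \emph{Phys. Rev. E} 64, 2001.
\bibitem{BKM} E. Bacry, A. Kozhemyak and J.-F. Muzy. Log-normal continuous cascade model of asset returns: aggregation properties and estimation. \emph{Quant. Finance} 13, 2013.
\bibitem{Ber} N. Berestycki. An elementary approach to Gaussian multiplicative chaos. \emph{Electron. Commun. Probab.} 22, 2017.
\bibitem{BJR} M. Bibinger, M. Jirak and M. Rei\ss. Volatility estimation under one-sided errors with applications to limit order books. \emph{Ann. Appl. Probab.} 26, 2016.
\bibitem{BRR} P. Bickel, Y. Ritov and T. Ryd\'en. Asymptotic normality of the maximum-likelihood estimator for general hidden Markov models. \emph{Ann. Statist.} 26, 1998.
\bibitem{BCL} F. J. Breidt, N. Crato and P. de Lima. The detection and estimation of long memory in stochastic volatility. \emph{J. Econometrics} 83, 1998.
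\bibitem{BF} A. Brouste and M. Fukasawa. Local asymptotic normality property for fractional Gaussian noise under high-frequency observations. \emph{Ann. Statist.} 46, 2018.
\bibitem{CK} P. Chigansky and M. Kleptsyna. Estimation of the Hurst parameter from continuous noisy data. \emph{Electron. J. Stat.} 17, 2023.
\bibitem{CHLRS} C. Chong, M. Hoffmann, Y. Liu, M. Rosenbaum and G. Szymanski. Statistical inference for rough volatility: minimax theory. \emph{Ann. Statist.} 52, 2024.
\bibitem{CM} C. Chong and F. Mies. Likelihood asymptotics of stationary Gaussian arrays. arXiv:2502.09229.
\bibitem{Dahlhaus} R. Dahlhaus. Efficient parameter estimation for self-similar processes. \emph{Ann. Statist.} 17, 1989.
\bibitem{FTW} M. Fukasawa, T. Takabatake and R. Westphal. Consistent estimation for fractional stochastic volatility model under high-frequency asymptotics. \emph{Math. Finance} 32, 2022.
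\bibitem{GJR} J. Gatheral, T. Jaisson and M. Rosenbaum. Volatility is rough. \emph{Quant. Finance} 18, 2018.
\bibitem{GH} A. Gloter and M. Hoffmann. Estimation of the Hurst parameter from discrete noisy data. \emph{Ann. Statist.} 35, 2007.
\bibitem{IH} I. Ibragimov and R. Has'minskii. \emph{Statistical Estimation: Asymptotic Theory}. Springer, 1981.
\bibitem{LCY} L. Le Cam and G. Yang. On the preservation of local asymptotic normality under information loss. \emph{Ann. Statist.} 16, 1988.
\bibitem{RV} R. Rhodes and V. Vargas. Gaussian multiplicative chaos and applications: a review. \emph{Probab. Surv.} 11, 2014.
\bibitem{Sav} G. Savar\'e. Regularity results for elliptic equations in Lipschitz domains. \emph{J. Funct. Anal.} 152, 1998.
\bibitem{SLY} S. Shi, X. Liu and J. Yu. Fractional stochastic volatility model. Working paper, 2021.
\bibitem{Sz} G. Szymanski. Optimal estimation of the rough Hurst parameter in additive noise. arXiv:2205.13035.
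\bibitem{ST} G. Szymanski and T. Takabatake. Asymptotic efficiency for fractional Brownian motion with general noise. arXiv:2311.18669.
\bibitem{TYZ} T. Takabatake, J. Yu and C. Zhang. Optimal estimation for general Gaussian processes. arXiv:2509.04987.
\bibitem{vH} R. van Handel. The stability of conditional Markov processes and Markov chains in random environments. \emph{Ann. Probab.} 37, 2009.
\bibitem{WMB} P. Wu, J.-F. Muzy and E. Bacry. From rough to multifractal volatility: the log S-fBM model. arXiv:2201.09516.
\bibitem{ZBM} O. Zarhali, E. Bacry and J.-F. Muzy. The Log S-fBM model: statistical analysis. arXiv:2609.09405.
\end{thebibliography}

\appendix

\section{Gaussian estimates}\label{app:gauss}

Let $\cH$ be the completion of the zero-mean functions in $C_c^\infty(\R)$ for the norm
\[
\|\varphi\|^2=\Var X(\varphi)=c_\theta\int|\hat\varphi(\lambda)|^2|\lambda|^{-1-2H}\dd\lambda .
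\]
By \eqref{eq:scales}, $c_\theta$ is continuous and positive on $\Theta$. Let $\cH_I$ be the closure of the functions supported in $I$, and $\pi_I$ the orthogonal projection on $\cH_I$. The Cameron--Martin norm is $\|f\|_*=\sup_{\|\varphi\|\le1}\int f\varphi$. Suppose that $\varphi$ has zero mean, $f\in C^2$, and both are supported in an interval of length $d$. Plancherel's identity and scaling give
\begin{equation}\label{eq:norms}
\|\varphi\|\lesssim d^{H+1/2}\|\varphi\|_{L^2},\qquad\|f\|_*\lesssim d^{3/2-H}\|f''\|_{L^2}.
\end{equation}

\subsection{Correlations}

\begin{lemma}\label{lem:corr}
Let $V$ and $V'$ have unit variance and be measurable with respect to $\cF_{[0,\ell]}$ and $\cF_{[x\ell,(x+1)\ell]}$, where $x\ge1$. Then $|\Cov(V,V')|\lesssim x^{2H-2}$. The bound improves to $x^{2H-4}$ if $V$ and $V'$ are unchanged when a linear function is added to $X$. Moreover, $c_j=\Cov(R_1,R_{1+j})$ satisfies $|c_{j+1}-c_j|\lesssim j^{2H-3}$.
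\end{lemma}

\begin{proof}
We may replace $V$ and $V'$ by their conditional expectations given $X$, and assume $\ell=1$ and $x\ge3$. Let $\mathsf C_x$ be the operator on $\cH_{[0,1]}$ defined by $\langle\varphi,\mathsf C_x\varphi'\rangle=\langle\varphi,\varphi'(\cdot-x)\rangle$. Its kernel is given by \eqref{eq:cov}, and we may subtract from it functions of one variable. After this subtraction, the kernel and its derivatives are $O(x^{2H-2})$ on $[-\frac12,\frac32]^2$. A smooth cut-off and \eqref{eq:norms}, applied in each variable, give $\|\mathsf C_x\|_{\rm op}\lesssim x^{2H-2}$. The same argument gives $\|\mathsf C_{x+1}-\mathsf C_x\|_{\rm op}\lesssim x^{2H-3}$.

On the subspace $\{\int t\varphi(t)\dd t=0\}$ we may also subtract functions that are affine in one variable, and the bound becomes $x^{2H-4}$. Variables that are invariant under linear functions depend only on this subspace.

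The Wiener chaos expansion gives $\Cov(V,V')=\sum_{k\ge1}\langle v_k,\mathsf C_x^{\otimes k}v_k'\rangle$, with $\sum\|v_k\|^2\le1$ and $\sum\|v_k'\|^2\le1$. This proves the first two claims. For the last one, note that $\|\mathsf C_{j+1}^{\otimes k}-\mathsf C_j^{\otimes k}\|_{\rm op}\le k2^{1-k}\|\mathsf C_{j+1}-\mathsf C_j\|_{\rm op}$ for large $j$.
\end{proof}

Let $Z(t)$ interpolate linearly the values $Z_i-\E R_1$ at the points $i-\frac12$. Put $\beta=(2H+1)/3\in(0,1)$.

\begin{lemma}\label{lem:proxy}
For every $\nu\in L^2(\R)$ with compact support,
\[
\Big\|\int\nu Z-X(\nu)\Big\|_2^2\lesssim\int|\hat\nu(\lambda)|^2(1+|\lambda|^{-\beta})\,\dd\lambda .
\]
\end{lemma}

\begin{proof}
The interpolation of the $\bar X_i$ at $t$ is $X(K_t)$, where $K_t$ is a convex combination of the indicators of two cells. It has mass one and mean $t$. Hence $K_t-\delta_t$ is the second derivative of a bounded function supported in $[t-2,t+2]$. It follows that $\int\nu(t)K_t\dd t-\nu=f''$ with $\|f\|_{L^2}+\|f''\|_{L^2}\lesssim\|\nu\|_{L^2}$. Since $|\lambda|^{3-2H}\le1+\lambda^4$, we get $\|f''\|\lesssim\|\nu\|_{L^2}$.

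It remains to treat the $R_i$. Since $2H-2\le\beta-1$, Lemma~\ref{lem:corr} gives $|c_j|\lesssim j^{\beta-1}$ and $|c_{j+1}-c_j|\lesssim j^{\beta-2}$. Summation by parts over $j\ge1/|\lambda|$ shows that $(R_i)$ has a spectral density $\lesssim|\lambda|^{-\beta}$ on $[-\pi,\pi]$. Let $\hat a$ be the Fourier series of the coefficients of the $R_i$ in $\int\nu Z$, and let $\mathsf s(\lambda)=4\lambda^{-2}\sin^2(\lambda/2)$. Poisson's formula and $\sum_k\mathsf s(\lambda+2\pi k)=1$ give
\[
|\hat a(\lambda)|^2\le\sum_k|\hat\nu(\lambda+2\pi k)|^2\,\mathsf s(\lambda+2\pi k).
\]
We conclude because $\mathsf s(\lambda+2\pi k)\lesssim\lambda^2$ for $k\ne0$.
\end{proof}

\subsection{The latent score}
Define $g_{x,s}\in\cH$ by $\langle g_{x,s},\varphi\rangle=\sqrt{w_\theta(s)}\int\psi_{x,s}\varphi$. Integrals in $(x,s)$ are taken against $s^{-2}\dd x\,\dd s$. By \eqref{eq:scales}, $\varphi\mapsto\langle g_{\cdot,\cdot},\varphi\rangle$ is an isometry. So for any family $a_{x,s}\in\cH$,
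\begin{equation}\label{eq:bessel}
\Big\|\int a\otimes g\Big\|_{\rm HS}^2\le\int\|a\|^2 .
\end{equation}
If we replace $w_\theta$ by $(1+b)w_\theta$, the covariance operator on $\cH_I$ becomes $\mathrm{Id}+T_I$, where
\[
T_I=T_I[b]=\int b(s)\,\pi_Ig_{x,s}\otimes\pi_Ig_{x,s},\qquad\|T_I\|_{\rm op}\le\sup|b| .
\]
The vector $\pi_Ig_{x,s}$ vanishes unless the support of $\psi_{x,s}$ meets $I$. By \eqref{eq:norms}, its norm is $\lesssim\min(1,|I|/s)^{1-H}$; for $s>|I|$, first subtract a constant from $\psi_{x,s}$ and cut it off near $I$. With $c=\min(1,2-2H_+)$ and $|I|\ge1$, \eqref{eq:bessel} yields
\begin{equation}\label{eq:HS}
\|T_I[b]\|_{\rm HS}^2\lesssim|I|\int_0^\infty b(s)^2\max(s^{-2},s^{-1-c})\,\dd s .
\end{equation}
If $T_I$ has eigenvalues $\lambda_k$ and unit eigenvectors $\varphi_k$, we put
\[
\Delta_I=\Delta_I[b]=\frac1{2\sqrt N}\sum_k\lambda_k(X(\varphi_k)^2-1),\qquad\text{so that}\quad\Var\,\Delta_I=\frac{\|T_I\|_{\rm HS}^2}{2N}.
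\]

\begin{lemma}\label{lem:quad}
Let $b=b_N$ be uniformly bounded and supported in a fixed interval $[r,1/r]$.
\begin{enumerate}[(1)]
\item $\|\Delta_I\|_4\lesssim\sqrt{|I|/N}$.
\item Let $A$ and $B$ be disjoint subintervals of $I\subset[0,N]$ with $|I|-|A|-|B|=o(N)$. Then $\|\Delta_I-\Delta_A-\Delta_B\|_2\to0$, uniformly in $\theta$.
\item If $\theta$ is fixed and $A$, $B$ are disjoint intervals of length $N$, then $\E[\Delta_A\Delta_B]\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:HS} and hypercontractivity.

Let $\widetilde T_E=\int_{x\in E}b\,g\otimes g$. This is additive in $E$, and $\|\widetilde T_E\|_{\rm HS}^2\lesssim|E|$. By \eqref{eq:bessel},
\[
\|T_I-\widetilde T_I\|_{\rm HS}^2\lesssim\int b^2\,\|\pi_Ig_{x,s}-1_{x\in I}\,g_{x,s}\|^2 .
\]
The distance from $g_{0,s}$ to $\cH_{[-L,L]}$ decreases to zero as $L\to\infty$. It is an infimum of continuous functions of $(\theta,s)$, so by Dini's theorem the convergence is uniform on $\Theta\times[r,1/r]$. The right-hand side is therefore $o(|I|)$, which proves (2).

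For (3), we have $|\langle\widetilde T_A,\widetilde T_B\rangle_{\rm HS}|\le\int_{x\in A}\int_{x'\notin A}|b(s)b(s')|\langle g_{x,s},g_{x',s'}\rangle^2$. This is $o(N)$ by dominated convergence, because $\int\langle g_{0,s},g_{x',s'}\rangle^2=\|g_{0,s}\|^2$ is finite.
\end{proof}

\section{A conditional central limit theorem}\label{app:CLT}

In this appendix, Assumptions~\ref{as:loc} and \ref{as:overlap} hold and $b$ is as in Lemma~\ref{lem:quad}. We work under an arbitrary sequence $\theta_N\in\Theta$.

\begin{theorem}\label{thm:CLT}
Let $\Delta=\Delta_{[0,N]}$, $\zeta=\E[\Delta|\cY]$ and $v_N=\Var\,\Delta-\Var\,\zeta$. For every $t\in\R$,
\[
\E[e^{it(\Delta-\zeta)}\,|\,\cY]-e^{-t^2v_N/2}\to0\quad\text{in probability}.
\]
Moreover, $\zeta$ differs by $o_\PP(1)$ from a $\cY_{[0,N-1]}$-measurable variable.
\end{theorem}

\subsection{Decoupling across a gap}

\begin{proposition}\label{prop:dec}
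Let $A$ and $B$ be intervals with integer endpoints, at distance at least $m$, such that $\mathrm{diam}(A\cup B)\le\Gamma\min(|A|,|B|)$. Let $V$ and $V'$ be bounded by one and measurable with respect to $\cX_A$ and $\cX_B$. Then
\[
\big\|\E[VV'|\cY_{A\cup B}]-\E[V|\cY_A]\,\E[V'|\cY_B]\big\|_1\le C_\Gamma\,m^{-\delta}.
\]
\end{proposition}

\begin{proof}
Constants may depend on $\Gamma$, and we may assume that $m$ is large. Let $A=[0,a]$, with $B$ on its right, and fix the level of $X$ by $\bar X_1=0$. Put
\[
X^A=\E[X|\cX_A],\qquad\widehat X=Z_1+\E[X^A-Z_1|\cY_A],\qquad e=X^A-\widehat X .
\]
We show that $e$ is small near $B$ in the Cameron--Martin norm.

\emph{Step 1: smoothness.} Let $t=a+d$ with $d>0$. Near $t$, the part of \eqref{eq:scales} with $s\le d/4$ is independent of $\cX_A$. The remaining part is smooth, and its $j$-th derivative has variance $\lesssim d^{2H-2j}$ for $j\ge1$. Conditional expectations are contractions. Hence $e$ is smooth on $(a,\infty)$ and
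\begin{equation}\label{eq:smooth}
\|e^{(j)}(a+d)\|_2\lesssim d^{H-j},\qquad j=1,2,3 .
\end{equation}

\emph{Step 2: the data reveal $X^A$.} Let $m/4\le d\le4\Gamma a$, $\ell=\sqrt d$ and $\eta\in(0,1)$. Write $\chi_{x,s}$ for the probability density proportional to $\psi_{x,s}$. With $d'=d/(8\Gamma)$, put
\[
\chi=\chi_{a+d,\eta d},\qquad\chi^0=\chi_{a-d',d'},\qquad\varphi=\chi-\chi^0 .
\]
Then $X^A(\chi)=X(\chi^0)+X(\pi_A\varphi)$. We regularise $\pi_A\varphi$ by moving the boundary of $A$, in the spirit of the method of translations \cite{Sav}.

Let $\tau$ be an affine map that moves the points of $A$ by $O(\ell)$. Its slope is $1+O(\ell/d)$, and it moves the support of $\varphi$ by $O(\ell)$. By \eqref{eq:norms}, the push-forward $\tau_*\varphi$ satisfies
\[
\|\varphi\|\lesssim d^H\eta^{-1/2},\qquad\|\tau_*\varphi-\varphi\|\lesssim d^H\eta^{-3/2}\ell/d .
\]
Let $I\subset A$ be an interval whose endpoints are within $4\ell$ of those of $A$, and choose $\tau$ with $\tau I=A$. Self-similarity gives $\|\pi_I\varphi\|=(\tau')^{-H}\|\pi_A\tau_*\varphi\|$. By Pythagoras' theorem,
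\[
\|\pi_A\varphi-\pi_I\varphi\|^2=\|\pi_A\varphi\|^2-\|\pi_I\varphi\|^2\lesssim d^{2H}\eta^{-2}\ell/d .
\]
Take $A'=[3\ell,a-3\ell]$. For $|x|\le\ell$, the translate of $\pi_{A'}\varphi$ by $x$ is $\pi_{A'+x}(\varphi(\cdot-x))$. By the last two displays, it lies within $Cd^{H-1/4}\eta^{-3/2}$ of $\pi_A\varphi$. Averaging over $x$, the same holds for $\nu=(\pi_{A'}\varphi)*\chi_{0,\ell}$.

The function $\nu$ has zero mean and is supported in $[1,a-1]$. Since $1+2H=3\beta$,
\[
\int|\hat\nu|^2(1+|\lambda|^{-\beta})\lesssim\ell^{-2\beta}\|\varphi\|^2,\qquad\int|\widehat{\chi^0}|^2(1+|\lambda|^{-\beta})\lesssim d^{\beta-1}=d^{2H-2\beta}.
\]
Lemma~\ref{lem:proxy} now gives $\|X^A(\chi)-\int(\chi^0+\nu)Z\|_2\lesssim d^{H-\delta}\eta^{-3/2}$. The variable $\int(\chi^0+\nu)Z-Z_1$ is $\cY_A$-measurable, so $\|e(\chi)\|_2$ obeys the same bound.

By \eqref{eq:smooth}, $\|e(a+d)-e(\chi)\|_2\lesssim\eta d^H$. Taking for $\eta$ a small negative power of $d$, we obtain $\|e(a+d)\|_2\lesssim d^{H-\delta}$. We interpolate this with the case $j=3$ of \eqref{eq:smooth}, using the Landau--Kolmogorov inequality on dyadic intervals. This gives
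\begin{equation}\label{eq:small}
\|e^{(j)}(a+d)\|_2\lesssim d^{H-j-\delta},\qquad j=0,1,2,\quad m/4\le d\le4\Gamma a .
\end{equation}

\emph{Step 3: a Cameron--Martin shift.} Take a smooth dyadic partition of unity $(\upsilon_d)$, with $\upsilon_d$ supported in $a+[d/2,2d]$. Let $f=\sum\upsilon_de$, where the sum runs over the dyadic $d\in[m/2,2\Gamma a]$. Then $f=e$ on $B$ and $f=0$ on $A$. By \eqref{eq:norms} and \eqref{eq:small},
\[
\E\|f\|_*\lesssim\sum_dd^{-\delta}\lesssim m^{-\delta}.
\]

The Gaussian field $X-X^A$ is independent of $\cF_A$. Its value at a test function $\varphi$ is $X\big((\mathrm{Id}-\pi_A)(\varphi-1_{[0,1]}\int\varphi)\big)$. Since $f$ vanishes on $A$, we have $|\int f\varphi|\le\|f\|_*\|(X-X^A)(\varphi)\|_2$. So, given $\cF_A$, shifting this field by $f$ changes its law by at most $\|f\|_*$ in total variation. On $B$ we have
\[
X-Z_1=(\widehat X-Z_1)+(X-X^A)+f .
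\]
If we drop $f$, the right-hand side becomes conditionally independent of $\cF_A$ given $\cY_A$.

Every variable measurable with respect to $\mathcal G=\cY_{A\cup B}\vee\cX_B$ is a function of $\cY_A$, of $X-Z_1$ on $B$, and of the $U_i$ in $B$. Therefore
\[
\|\E[V|\mathcal G]-\E[V|\cY_A]\|_1\lesssim m^{-\delta}.
\]
Hence $\E[VV'|\cY_{A\cup B}]$ is within $Cm^{-\delta}$ of $\E[V|\cY_A]\,\E[V'|\cY_{A\cup B}]$ in $L^1$. The mirror image of the argument gives $\|\E[V'|\cY_{A\cup B}]-\E[V'|\cY_B]\|_1\lesssim m^{-\delta}$, which completes the proof.
\end{proof}

\subsection{Erasing a window}
The next argument is related to the finite energy property used in percolation. Let $0<y<y'\le1$, and let $I=[0,L]$ with $L\le N$ and $L\sim y'N$. We view $V=(e^{it\Delta_I})_{t\in\R}$ as a random unit vector of $L^2(\mathcal N(0,1))$, whose norm we denote by $|\cdot|$.

\begin{proposition}\label{prop:erase}
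Fix $m$, and let $\mathcal A=\{\lfloor yN\rfloor+j(m+1):0\le j<\sqrt N\}$. Then
\[
\min_{a\in\mathcal A}\E\big|\E[V|\cY_I]-\E[V|\cY_{I\setminus(a,a+m)}]\big|^2\to0 .
\]
\end{proposition}

\begin{proof}
We use \eqref{eq:bumps}, with the level fixed by $\bar X_1^\circ=0$. Given $X^\circ$, the pairs $(G_i,Y_i)$, where $G_i=(G_{ij})_j$, are independent. Fix $\eta>0$. For $a<i\le a+m$, the variables $c_i=Z_a-\bar X_i^\circ$ are bounded in $L^2$. Choose $M$ such that they all lie in $[-M,M]$ with probability at least $1-\eta$. Let $K$ and $\rho$ be given by Assumption~\ref{as:overlap} for $M$ and $\eta/m$.

We modify the sample as follows. Draw $a$ uniformly from $\mathcal A$. For $a<i\le a+m$, let $Y_i'$ be $Z_a\one$ plus an independent draw from $\rho$. Then draw $G_i'$ from a fixed version of the conditional law of $G_i$ given $X^\circ$ and $Y_i=Y_i'$. Leave the other cells unchanged.

Let $D_i$ be the minimum of $K$ and the density of the absolutely continuous part of $\rho^{c_i}$ with respect to $Q_i$, evaluated at $Y_i-\bar X^\circ_i\one$. Put $D^a=\prod_{a<i\le a+m}D_i$. Given $a$, the law of $(X^\circ,G',Y')$ dominates $D^a$ times the law of $(X^\circ,G,Y)$. We have
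\[
0\le D^a\le K^m,\qquad\E[D^a|X^\circ]\le1,\qquad\E D^a\ge1-3\eta .
\]
The $D^a$, $a\in\mathcal A$, involve disjoint sets of cells, so they are independent given $X^\circ$. If $\bar D$ is their average, the total variation distance between the laws of $(X^\circ,G',Y')$ and $(X^\circ,G,Y)$ is at most
\begin{equation}\label{eq:TV}
\E(1-\bar D)_+\le3\eta+K^mN^{-1/4}.
\end{equation}

Let $V'$ be computed like $V$ from $(X^\circ,G')$. Adding to $X$ a function represented by $f^*\in\cH$ changes $\Delta_I$ by
\[
N^{-1/2}\big(X(T_If^*)+\tfrac12\langle f^*,T_If^*\rangle\big),
\]
and $\|T_I\|_{\rm op}\lesssim1$. In our case the function is a combination of the $mq$ bumps of the window, with coefficients $G_{ij}'-G_{ij}$. Up to a mass $3\eta$, the law of the new $G'_{ij}$ is dominated by $K^m$ times the Gaussian law. Hence $\E|V'-V|\le6\eta+o(1)$.

Write $\E[V|\cY_I]=\Lambda(Y)$, where $\Lambda$ is invariant under common shifts and $|\Lambda|\le1$. The sample $Y'$ is a function of $Y$ and of independent variables. Using \eqref{eq:TV}, we get
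\[
\E\langle\Lambda(Y),\Lambda(Y')\rangle=\E\langle V,\Lambda(Y')\rangle\approx\E\langle V',\Lambda(Y')\rangle\approx\E\langle V,\Lambda(Y)\rangle=\E|\Lambda(Y)|^2\approx\E|\Lambda(Y')|^2,
\]
where each error is $O(\eta)+o(1)$. Thus $\E|\Lambda(Y)-\Lambda(Y')|^2\le C\eta+o(1)$, with an absolute constant $C$.

The same bound holds conditionally on at least one value of $a$. Given $a$, the variable $\Lambda(Y')$ depends only on $\cY_{I\setminus(a,a+m)}$ and on independent variables. The conditional expectation is the best approximation of this form, and $\eta$ is arbitrary.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:CLT}}
Let $m\to\infty$ slowly enough for Proposition~\ref{prop:erase} to remain valid. Let $A$ and $B$ be the two components of $I\setminus(a,a+m)$ for the best $a$. Lemma~\ref{lem:quad}(2) and Proposition~\ref{prop:dec} give
\[
\big\|\E[e^{it\Delta_I}|\cY_I]-\E[e^{it\Delta_A}|\cY_A]\,\E[e^{it\Delta_B}|\cY_B]\big\|_1\to0 .
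\]
This holds first in the mean over $t$, and then for every $t$, because the left-hand side is uniformly Lipschitz in $t$. Iterating, we find for each fixed $k$ intervals $B_j$, with endpoints within $o(N)$ of $(j-1)N/k$ and $jN/k$, such that
\[
\Big\|\E[e^{it\Delta}|\cY]-\prod_{j\le k}\E[e^{it\Delta_{B_j}}|\cY_{B_j}]\Big\|_1\to0 .
\]

Let $\zeta_j$ and $V_j$ be the conditional mean and variance of $\Delta_{B_j}$ given $\cY_{B_j}$. By Taylor's formula and Lemma~\ref{lem:quad}(1), the $j$-th factor is within $C_tk^{-3/2}$ of $e^{it\zeta_j-t^2V_j/2}$ in $L^1$. By Lemma~\ref{lem:corr},
\[
\Var\sum_jV_j\lesssim k^{-2}\sum_{i,j\le k}(1+|i-j|)^{2H_+-2},
\]
which tends to zero as $k\to\infty$. Now let $k=k_N\to\infty$ slowly, and put $\zeta'=\sum_j\zeta_j$ and $v'=\sum_j\E V_j\lesssim1$. We have shown that $\E[e^{it(\Delta-\zeta')}|\cY]-e^{-t^2v'/2}\to0$ in probability, for every $t$.

So the conditional law of $\Delta-\zeta'$ approaches $\mathcal N(0,v')$ weakly, in probability. Its fourth central moment is bounded in expectation, so its mean and variance converge as well. This means that $\zeta-\zeta'\to0$ and $\Var(\Delta|\cY)-v'\to0$ in probability. Uniform integrability gives $v_N-v'\to0$. Finally, $\zeta_k\to0$, and $\zeta'-\zeta_k$ is $\cY_{[0,N-1]}$-measurable. \qed

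\section{Proof of Theorem~\ref{thm:LAN}}\label{app:LAN}

\subsection{Reduction to a band of scales}
Let $\PP^r_h$ be the law of the data when the noise function is $F_\theta$ and the weight is $w_{\theta+h}$ on $(r,1/r]$ and $w_\theta$ elsewhere. For small $h$ and $s\ge1$, we have $|w_{\theta+h}/w_\theta-1|\lesssim|h|s^{c/4}$. The Hellinger distance between two centred Gaussian laws, one of which has covariance at least $\frac12\mathrm{Id}$, is bounded by a constant times the Hilbert--Schmidt distance of their covariances. Hence \eqref{eq:HS} and Assumption~\ref{as:fine} give a function $\omega_1$ with $\omega_1(0+)=0$ such that
\begin{equation}\label{eq:band}
\mathfrak h(\PP^N_{\theta+h},\PP^r_h)\le\omega_1(r)\sqrt N|h|\qquad\text{for }|h|\le h_0(r).
\end{equation}

The family $(\PP_h^r)$ is the image of a Gaussian family on $\cX_{[0,N]}$ under a fixed Markov kernel. That Gaussian family is differentiable in quadratic mean at $h=0$, with score $\sqrt N\Delta^r$, where
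\[
\Delta^r=\Delta_{[0,N]}\big[1_{(r,1/r]}\,\partial_\theta\log w_\theta\big].
\]
Markov kernels preserve differentiability in quadratic mean and replace the score by its conditional expectation \cite{LCY}. So $(\PP^r_h)$ has score $\sqrt N\zeta^r$, with $\zeta^r=\E[\Delta^r|\cY]$.

Letting $h\to0$ along the axes in \eqref{eq:band} gives $\|\zeta^r-\zeta^{r'}\|_2\lesssim\omega_1(r)+\omega_1(r')$. Thus $\zeta^r$ has a limit $\zeta_N(\theta)$ as $r\to0$, and
\begin{equation}\label{eq:scoreapprox}
\|\zeta_N(\theta)-\zeta^r\|_2\lesssim\omega_1(r).
\end{equation}
By \eqref{eq:band} again, $(\PP_\theta^N)$ is differentiable in quadratic mean with score $\sqrt N\zeta_N(\theta)$. Together with Lemma~\ref{lem:quad}(1), \eqref{eq:scoreapprox} shows that $|\zeta_N(\theta)|^2$ is uniformly integrable. In particular, $\cI_N$ is bounded.

\subsection{Proof of (1)}
Fix $r$, and put $h=u_N/\sqrt N$, $\Delta=u_N^\top\Delta^r$ and $\zeta=u_N^\top\zeta^r$. The perturbation of the latent covariance has eigenvalues $\lambda_k$ with $\max|\lambda_k|\to0$ and $\sum\lambda_k^2\lesssim1$. So the latent likelihood ratio $\mathcal L$ satisfies
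\[
\log\mathcal L=\frac12\sum_k\Big(\frac{\lambda_kX(\varphi_k)^2}{1+\lambda_k}-\log(1+\lambda_k)\Big)=\Delta-\frac12\Var\,\Delta+o_\PP(1),
\]
and $\E\mathcal L^2=\prod_k(1-\lambda_k^2)^{-1/2}\lesssim1$. By Lindeberg's theorem, $\Delta$ is asymptotically normal.

We apply Theorem~\ref{thm:CLT} to the bounded Lipschitz function $\min(K,e^x)$, and then let $K\to\infty$. This yields
\[
\frac{\dd\PP_h^r}{\dd\PP^N_{\theta_N}}=\E[\mathcal L|\cY]=\exp\Big(\zeta+\frac{v_N-\Var\,\Delta}2\Big)+o_\PP(1)=\exp\Big(\zeta-\frac12\Var\,\zeta\Big)+o_\PP(1).
\]
Theorem~\ref{thm:CLT} also gives $\E e^{it\Delta}=e^{-t^2v_N/2}\,\E e^{it\zeta}+o(1)$, for any bounded sequence $u_N\in\R^2$. Hence $\E e^{it\zeta}=e^{-t^2\Var\zeta/2}+o(1)$. We now let $r\to0$ and use \eqref{eq:band} and \eqref{eq:scoreapprox}. This proves (1).

By Le Cam's first lemma, the laws in \eqref{eq:LAN} are mutually contiguous, so the likelihood ratios are uniformly integrable. By the last claim of Theorem~\ref{thm:CLT}, these ratios and $\zeta_N$ are asymptotically $\cY_{[0,N-1]}$-measurable. Conditioning them on a $\sigma$-field between $\cY_{[0,N-1]}$ and $\cY$ therefore changes them by $o(1)$, in $L^1$ and $L^2$ respectively. This justifies the last sentence of the theorem.

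\subsection{Proof of (2)}
Suppose that $u_N^\top\cI_N(\theta_N)u_N\to0$ along a subsequence, with $|u_N|=1$. Fix $K$, and choose bounded $u'_N$ such that $\theta_N+u'_N/\sqrt N$ and $\theta_N+(u'_N+Ku_N)/\sqrt N$ both lie in $\Theta$. By \eqref{eq:LAN} and contiguity, the total variation distance between the two corresponding laws tends to zero. For large $K$, this contradicts the existence of a $\sqrt N$-consistent estimator.

\subsection{Proof of (3)}
Fix $\theta$ and $u$. For an integer $L$, put $\ell=L+\lceil\sqrt L\,\rceil$ and $B_j=[j\ell,j\ell+L]$. Let $S_j$ be the score of $\cY_{B_j}$ in the direction $u$, and let $C_j=\Cov(S_0,S_j)$. Thus $C_0=L\,u^\top\cI_Lu$.

Fix $j\ge1$ and let $L\to\infty$. By Proposition~\ref{prop:dec} and truncation, the conditional expectations of $u^\top\Delta^r_{B_0}$ and $u^\top\Delta^r_{B_j}$, given $\cY_{B_0}$ and $\cY_{B_j}$, have asymptotically the same covariance as these variables themselves. Lemma~\ref{lem:quad}(3) and \eqref{eq:scoreapprox} then give $C_j=o(L)$. By Lemma~\ref{lem:corr}, $|C_j|\lesssim Lj^{2H-2}$, which is summable. Hence $\sum_{j\ge1}|C_j|=o(L)$.

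Let $k=\lfloor N/\ell\rfloor$ and $S=\sqrt N\,u^\top\zeta_N$. Since $S_j=\E[S|\cY_{B_j}]$,
\[
N\,u^\top\cI_Nu\ge2\,\Cov\Big(S,\sum_{j<k}S_j\Big)-\Var\sum_{j<k}S_j\ge k\Big(C_0-2\sum_{j\ge1}|C_j|\Big).
\]
Therefore $\liminf_Nu^\top\cI_Nu\ge\limsup_Lu^\top\cI_Lu$. \qed

\section{Proof of the results of Section~\ref{sec:est}}

\subsection{Proof of Proposition~\ref{prop:QV}}
By self-similarity, $d_{0,\ell}=\gamma c(H)\ell^H(\mathsf G_\theta+\mathsf E_\theta)$. Here $c$ is smooth and positive, $\mathsf G_\theta$ is standard Gaussian, and $\mathsf E_\theta=e_\ell(\theta)/(\gamma c(H)\ell^H)$. Rescaling $\mathcal W$ shows that $\theta\mapsto\mathsf G_\theta\in L^2$ is Lipschitz, uniformly in $\ell$. By Lemma~\ref{lem:corr}, $\|e_\ell\|_2^2\lesssim\ell^{\beta-1}$, so $\|\mathsf E_\theta\|_2\lesssim\ell^{-\beta}$. By Assumption~\ref{as:QV}(c), the Lipschitz constant of $\mathsf E_\theta$ is $o(1)+O(\ell^{-\delta}\log\ell)$. Hence
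\[
\tfrac12\log q_\ell(\theta)=\log(\gamma c(H))+H\log\ell+\epsilon_\ell(\theta),
\]
where the Lipschitz constant of $\epsilon_\ell$ tends to zero, uniformly in $N$.

Let $y_1$ and $y_2$ be the main terms at the levels $\ell$ and $\ell^2$. Then $H=(y_2-y_1)/\log\ell$ and $\log(\gamma c(H))=2y_1-y_2$. So $\theta$ is a Lipschitz function of $(y_1,y_2)$, uniformly in $\ell$. For a large fixed $\ell$, the map $\theta\mapsto(q_\ell,q_{\ell^2})$ therefore has a Lipschitz inverse, uniformly in $N$.

By Assumption~\ref{as:QV}(a),(b) and Lemma~\ref{lem:corr}, the $d_{j,\ell}^2$ have bounded variances and summable correlations. So both energy levels have variance $O(1/N)$, and the result follows. \qed

\subsection{Proof of Proposition~\ref{prop:onestep}}
Let $\theta_N'=\theta_N+u/\sqrt N$ be deterministic, with $u=u_N$ bounded. Write $\zeta,\cI$ and $\zeta',\cI'$ for the quantities at $\theta_N$ and $\theta'_N$. We expand the likelihood ratio of $\theta_N+v/\sqrt N$ to $\theta_N'$ in two ways, using \eqref{eq:LAN} and contiguity:
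\[
(v-u)^\top\zeta-\tfrac12v^\top\cI v+\tfrac12u^\top\cI u=(v-u)^\top\zeta'-\tfrac12(v-u)^\top\cI'(v-u)+o_\PP(1).
\]
This holds for all $v$ in a unit square. Comparing the two quadratic polynomials gives $\cI'=\cI+o(1)$ and $\zeta'=\zeta-\cI u+o_\PP(1)$. With arbitrarily high probability, $\bar\theta_N$ is one of a bounded number of such points $\theta_N'$. We conclude with Theorem~\ref{thm:LAN}(2). \qed

\section{Proof of Theorems~\ref{thm:models} and \ref{thm:eff}}\label{app:models}

We check the assumptions in each model, and conclude in Section~\ref{app:end}. Throughout, $h=\theta'-\theta$.

\subsection{Model I}\label{app:I}
Choose a fixed odd $p$ so large that the median of $p$ copies of $\varepsilon_1$ has a finite variance. Put $p$ observations in each cell, and divide the cell into $p$ equal parts. By self-similarity, the signal in \eqref{eq:intro} is the value of $X$ at the midpoints of these parts. The signal in \eqref{eq:LMSV} is the average of $X$ over them, with $H-1$ in place of $H$. In both cases $\gamma/\sigma$ is a smooth positive function of $H$.

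\emph{Assumptions~\ref{as:loc} and \ref{as:overlap}.} Take for $z$ the median. Take one non-negative bump $\phi_j$ in each part, positive at its midpoint. Then $Q_1$ is a tight random translate of a fixed law with a positive continuous density. So the uniform law on the unit cube is a suitable $\rho$.

\emph{Assumption~\ref{as:fine}.} By \eqref{eq:bumps}, the covariance of the sampled signal is bounded below by $c\,\mathrm{Id}$ on vectors with zero sum. For $r<1/p$, replacing $w_{\theta'}$ by the hybrid weight changes this covariance by a tridiagonal matrix. Its entries are $\lesssim\int_0^r|w_{\theta'}-w_\theta|\,\dd s/s$ for point values, and $\lesssim\int_0^r|w_{\theta'}-w_\theta|\,\dd s$ for averages. Both bounds are $\lesssim|h|r^\delta$, so the Hellinger distance is $\lesssim r^\delta\sqrt N|h|$.

\emph{A $\sqrt n$-consistent estimator.} For $k=1,2$, let $D_j^{(k)}$ be the second differences at lag $k$ of the observations in \eqref{eq:intro}, or of their partial sums in \eqref{eq:LMSV}. For a small fixed $t>0$,
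\[
\E\cos(tD_j^{(k)})=c_k\exp\big(-t^2\sigma^2(4-4^H)k^{2H}/2\big),
\]
where $c_k>0$ is known. These two moments determine $\vartheta$ smoothly.

The Gaussian parts of the $D_j^{(k)}$ have summable covariances. So the empirical moments are $Cn^{-1/2}$-Lipschitz functions of a standard Gaussian vector. They also change by $O(1/n)$ when one $\varepsilon_i$ changes. By the Gaussian concentration and bounded differences inequalities, the moment estimator satisfies
\begin{equation}\label{eq:subG}
\PP_\vartheta[\sqrt n\,|\widetilde\vartheta_n-\vartheta|>x]\le Ce^{-cx^2},
\end{equation}
uniformly on compact sets.

\emph{Maximum likelihood.} Let $\Lambda_n(u)$ be the likelihood ratio of $\vartheta+u/\sqrt n$ to $\vartheta$. It is smooth and positive, and \eqref{eq:subG} gives $\E\Lambda_n(u)^{1/2}\le Ce^{-c|u|^2}$. The score is a conditional expectation of the score of the noiseless model. The latter is a centred Gaussian quadratic form, and its variance is $O(n)$ by Theorem~\ref{thm:LAN} with $\varepsilon=0$. So the score is $O(\sqrt n)$ in $L^4$, uniformly, and
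\[
\E|\Lambda_n(u)^{1/4}-\Lambda_n(v)^{1/4}|^4\lesssim|u-v|^4 .
\]
By \cite[Section I.5]{IH}, these two bounds imply that the maximiser of $\Lambda_n$ is tight, and that $\Lambda_n$ is tight for uniform convergence on compact sets. The expansion \eqref{eq:LAN} is then locally uniform in $u$. So the maximum likelihood estimator has the same linear expansion as the one-step estimator.

\subsection{Model II}
Put $p\asymp n/r_n$ observations in each cell, at the midpoints $t_a$ of $p$ equal parts. Multiply the data by $\kappa=p^{1/\alpha}$. They become $X(t_a)+\kappa\varepsilon_a$, where $N\asymp r_n$ and
\begin{equation}\label{eq:gammaII}
\gamma=\sigma H^{1/2}(p/n)^Hp^{1/\alpha}
\end{equation}
stays in a compact subset of $(0,\infty)$. Let $f_\kappa$ be the density of $\kappa\varepsilon_1$, and let $\varrho_\kappa(y)=\kappa\varrho(y/\kappa)$. By \eqref{eq:edge}, and since $\alpha<2$,
\begin{equation}\label{eq:oneoverp}
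\int_{\varrho_\kappa\le x}f_\kappa\lesssim\frac{x^\alpha}p\quad(x>0),\qquad\int\min(1,\varrho_\kappa^{-2})f_\kappa\lesssim\frac1p .
\end{equation}

\emph{Assumptions~\ref{as:loc} and \ref{as:QV}.} Let $z(y)$ be the value, at the centre of the cell, of the greatest convex minorant of the points $(t_a,y_a)$. This statistic is monotone and commutes with the addition of affine functions. So it is $1$-Lipschitz for the supremum norm, and (b) holds.

Next, $|R_1|$ is at most the oscillation of $X$ on the cell plus the minima of $\kappa\varepsilon_a$ over its two halves. For a small $x_0$, such a minimum exceeds $x$ with probability at most $e^{-cx^\alpha}$ if $x\le x_0\kappa$, and at most $e^{-cp}\,\PP[\kappa\varepsilon_1>x]$ otherwise. This gives (a).

Finally, the increments of $X^{\theta'}-X^\theta$ on a cell have variance $\lesssim|h|^2|t-t'|^{H_-}$. By Dudley's bound, the oscillation of this process is $O(|h|)$ in $L^2$. So $e_\ell$ has a bounded Lipschitz constant, and (c) holds because $H_->0$.

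\emph{Assumption~\ref{as:overlap}.} Take $q=0$. Choose $M'$ such that $M+\sup_{[0,1]}|X-\bar X_1|\le M'$ with probability at least $1-\eta$. Let $\rho_1$ be the law $f_\kappa$ conditioned on $\{\varrho_\kappa\ge2M'\}$, and let $\rho=\rho_1^{\otimes p}$. On this set, $|f_\kappa(y)/f_\kappa(y-x)-1|\le C_{M'}/\varrho_\kappa(y)$ for $|x|\le M'$. By \eqref{eq:oneoverp}, the chi-square divergence of $\rho_1$ from $f_\kappa(\cdot-x)$ is at most $C_{M'}/p$. On the event above, it follows that $\int(\dd\rho^c/\dd Q_1)^2\dd Q_1\le e^{C_{M'}}$. Hence $(\rho^c-KQ_1)_+$ has mass at most $e^{C_{M'}}/K$.

\emph{Assumption~\ref{as:fine}.} We split the noise into a regular and a singular part, an idea used for Brownian motion in \cite{BJR}. Let $\chi$ be a smooth cut-off that equals $0$ within distance $1$ of the endpoints of the support of $f_\kappa$, and $1$ beyond distance $2$. Write $f_\kappa=\chi^4f_\kappa+(1-\chi^4)f_\kappa$. Each observation comes from the second component independently, with probability $\lesssim1/p$. We reveal the set $\Pi$ of these singular times, together with their noise values. This can only increase the Hellinger distance.

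The other noise variables have a density $f_0\propto\chi^4f_\kappa$. Let $l_a$ and $l_a'$ be the values of $-f_0'/f_0$ and $f_0''/f_0$ at the $a$-th of them. These variables are centred, and by \eqref{eq:edge} and \eqref{eq:oneoverp} they have variance $\lesssim1/p$.

Condition on $\Pi$. For $\tau\in[0,1]$, add $\tau\dot w$ to the hybrid weight, where $\dot w=(w_{\theta'}-w_\theta)1_{(0,r]}$. Let $\Psi$ be a smooth compactly supported function of the increments of the data. Gaussian interpolation gives
\[
\frac{\dd}{\dd\tau}\E_\tau\Psi=\frac12\int\dot w(s)\,\E_\tau\big[\partial^2_{\psi_{x,s}}\Psi\big]\,\frac{\dd x\,\dd s}{s^2},
\]
where $\partial_v$ is the derivative in the direction $(v(t_a))_a$.

Let $n_i$ be the number of points of $\Pi$ in $I_i=[i-3,i+2]$. Let $d_i$ be the minimum of $1$ and their mutual distances. For $x$ in the $i$-th cell, we choose a function $v=v_{x,s}$ that agrees with $\psi_{x,s}$ on $\Pi$:
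\begin{itemize}
\item if $\psi_{x,s}$ vanishes on $\Pi$, take $v=0$;
\item otherwise, if $s\ge d_i$, take $v=\psi_{x,s}$;
\item otherwise the support of $\psi_{x,s}$ contains exactly one $t\in\Pi$, and we take $v=\psi_{x,s}(t)\,\psi_{t,d_i}/\psi(0)$.
\end{itemize}
Put $\bar H=\max(H,H')$. The function $v$ is bounded and supported in $I_i$, and its Sobolev norm of order $\bar H+\frac12$ is $\lesssim\max(s,d_i)^{-\bar H}$. The field has spectral density $\gtrsim(1+|\lambda|)^{-1-2\bar H}$, so this norm dominates the Cameron--Martin norm.

Let $\mathsf G(v)$ be the Gaussian variable associated with the shift $v$, and let $v_a'=(\psi_{x,s}-v)(t_a)$. We integrate by parts in the signal along $v$, and in the regular noise along $v'$. This gives $\E_\tau[\partial^2_{\psi_{x,s}}\Psi]=\E_\tau[\Psi\,\Xi_{x,s}]$, where
\[
\Xi_{x,s}=\mathsf G(v)^2-\E\mathsf G(v)^2+2\mathsf G(v)\sum_av_a'l_a+\sum_{a\ne b}v_a'v_b'l_al_b+\sum_a(v_a')^2l_a' .
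\]
The Fisher information in $\tau$ is therefore at most the variance of $\frac12\int\dot w\,\Xi$.

Consider the kernels $\int\dot w\,v\otimes v$, $\int\dot w\,v\,v_a'$ and $\int\dot w\,v_a'v_b'$, with $x$ restricted to the $i$-th cell. The set of such $x$ with $v\ne0$ has measure at most $n_is$. So the Sobolev norms of the first two kernels, and the absolute value of the third, are bounded by a constant times
\[
K_i=(1+n_i)\int_0^r|\dot w(s)|\max(s,d_i)^{-2\bar H}\frac{\dd s}s\lesssim|h|\,r^{\epsilon}(1+n_i)\,d_i^{-2\epsilon}.
\]
Here $\epsilon=\min(H_-,\frac1{10})$ and $|h|\le\epsilon/4$.

These kernels are supported in $I_i$, which contains $O(p)$ sampling times, while $l_a$ and $l_a'$ have variance $O(1/p)$. For functions supported in the $I_i$, the squared Sobolev norm of the sum is bounded by a constant times the sum of the squared norms. The same is true for tensor products. So the Fisher information is $\lesssim\sum_iK_i^2$.

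Finally, $n_i$ has bounded moments and $\PP[d_i\le x]\lesssim x$. Hence $\E K_i^2\lesssim|h|^2r^{2\epsilon}$. Integrating in $\tau$ and averaging over $\Pi$ gives $\mathfrak h^2\lesssim N|h|^2r^{2\epsilon}$.

\subsection{Model III}
We rescale time so that the sampling step is one. Then $N=n$, $p=1$, $\gamma=\sigma\Delta_n^H$ and, up to a constant,
\[
Y_i=\log\mathsf M[i-1,i]+\log U_i^2,
\]
with $U_i$ standard Gaussian. We take $\Theta\subset[0,\frac12)\times(0,\infty)$, with $H_->0$ or $\gamma_+^2<2$. There is then $\bar\gamma^2<2$ such that $w_\theta(s)\le\bar\gamma^2$ for small $s$, uniformly on $\Theta$.

For a weight with this property, let $X^{\le1}$ and $X^{>1}$ be the parts of \eqref{eq:scales} with $s\le1$ and $s>1$. We normalise $\mathsf M$ as $e^{X^{>1}-X^{>1}(0)}$ times the mean-one exponential of $X^{\le1}$. The choice of normalisation only affects the level of the data. We use three standard facts \cite{RV,Ber}.
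\begin{itemize}
\item The mean-one exponential of the scales in $(\epsilon,1]$ converges almost surely as $\epsilon\to0$, to a measure without atoms.
\item The mass of an interval has finite moments of every order $q<2/\bar\gamma^2$, including negative orders. By Kahane's convexity inequality, the bounds are uniform in $\epsilon$ and in the weight.
\item For $H=0$, the limit is also obtained, in probability, from mollifications of the field with deterministic normalising constants.
\end{itemize}
The third fact shows that the data have the form \eqref{eq:obs}. The hybrid field differs from $X^\theta$ by a smooth function, so $F_\theta$ applied to it produces the measure $\mathsf M^{\rm hyb}$ of the hybrid weight, up to a constant factor.

Take $z(y)=y$. The moment bounds give Assumptions~\ref{as:loc} and \ref{as:QV}(a), and (b) holds since $H_+<\frac12$. Assumption~\ref{as:overlap} holds with $q=0$, because $\log U_1^2$ has a positive continuous density. The remaining conditions rest on the following estimate.

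\begin{lemma}\label{lem:GMC}
For every interval $J\subset[0,1]$ and $r\le\frac12$,
\[
\|\log\mathsf M^{\theta'}(J)-\log\mathsf M^{\rm hyb}(J)\|_2\le C_J\,r^\delta|h| .
\]
\end{lemma}

\begin{proof}
By Fatou's lemma, we may remove the scales below some $\epsilon>0$, provided the bounds do not depend on $\epsilon$. Interpolate linearly between the square roots of the two weights, with a parameter $\tau\in[0,1]$. Since $H_-\ge0$, their difference is $\lesssim|h||\log s|1_{s\le r}$. Let $\dot X_j$ be the derivative in $\tau$ of the part of the field with $2^{-j-1}<s\le2^{-j}$, and let $c_j=\Cov(\dot X_j(t),X^{\le1}(t))$. Then
\[
\partial_\tau\mathsf M(J)=\sum_{j:\,2^{-j-1}<r}D_j,\qquad D_j=\int_J(\dot X_j-c_j)\,\dd\mathsf M .
\]

Write $\mathsf M=\Lambda_j\mu_j$, where $\Lambda_j$ is the density due to the scales above $2^{-j}$, and $\mu_j$ is the mean-one exponential of the other scales. Split $D_j$ over the dyadic intervals $I$ of length $2^{-j}$. Given the scales above $2^{-j}$, the pieces are centred, and non-adjacent pieces are independent. Let $1<q<q'<\min(2,2/\bar\gamma^2)$. The von Bahr--Esseen inequality gives
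\[
\|D_j\|_q\lesssim2^{j/q}\max_I\Big\|\sup_I\Lambda_j\Big\|_q\Big\|\sup_I|\dot X_j-c_j|\,\mu_j(I)\Big\|_q .
\]

The oscillation of $\log\Lambda_j$ on $I$ has uniformly Gaussian tails. By H\"older's inequality, the first norm is $\lesssim2^{j\bar\gamma^2(q'-1)/2}$. By scaling and the moment bound of order $q'$, the second is $\lesssim j|h|2^{-j}$. As $q'\downarrow q$, the total exponent of $2^j$ tends to $(q-1)(\bar\gamma^2/2-1/q)<0$. So for $q'$ close to $q$, we get $\|D_j\|_q\lesssim|h|2^{-\delta j}$.

The negative moments of $\mathsf M(J)$ then give $\|D_j/\mathsf M(J)\|_1\lesssim|h|2^{-\delta j}$. On the other hand, $|D_j|/\mathsf M(J)\le\sup_{[0,1]}|\dot X_j-c_j|$, which is $\lesssim j^2|h|$ in $L^3$. Interpolating between these bounds gives $\|D_j/\mathsf M(J)\|_2\lesssim|h|2^{-\delta j}$. It remains to sum over $j$ and integrate over $\tau$.
\end{proof}

\emph{Assumption~\ref{as:fine}.} Given $\mathcal W$, the returns are independent centred Gaussian variables, and $\mathfrak h(\mathcal N(0,v),\mathcal N(0,v'))\lesssim|\log(v/v')|$. The squared Hellinger distance is jointly convex and subadditive over products. So Lemma~\ref{lem:GMC} and stationarity give $\mathfrak h^2\lesssim Nr^{2\delta}|h|^2$.

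\emph{Assumption~\ref{as:QV}(c).} Let $\dot X$ be the gradient in $\theta$ of the part of $X^\theta$ with $s>r$. It is a smooth field. We pass from $\theta$ to the hybrid weight by Taylor's formula, and from there to $\theta'$ by Lemma~\ref{lem:GMC}. As $h\to0$, we obtain in $L^2$, up to a term that does not depend on $i$,
\[
R_i^{\theta'}-R_i^\theta=h^\top V_i^\theta+O(r^\delta|h|)+o(|h|),\qquad V_i^\theta=\frac{\int_{i-1}^i\dot X\,\dd\mathsf M^\theta}{\mathsf M^\theta[i-1,i]}-\int_{i-1}^i\dot X\,\dd t .
\]
The variable $V_1^\theta$ is bounded by the oscillation of $\dot X$, and $\mathsf M^\theta$ is continuous in probability by Lemma~\ref{lem:GMC}. So $\{V_1^\theta:\theta\in\Theta\}$ is compact in $L^2$. The shift of $\mathcal W$ is ergodic, and the mean ergodic theorem holds uniformly on compact subsets of $L^2$. Hence the Lipschitz constant of $e_\ell$ is at most $Cr^\delta+o(1)$ as $\ell\to\infty$. Since $r$ is arbitrary, it tends to zero.

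\subsection{Conclusion}\label{app:end}
In each model, Theorem~\ref{thm:LAN} and Proposition~\ref{prop:onestep} now apply. An incomplete last cell is allowed by the last sentence of Theorem~\ref{thm:LAN}. Let $\theta(\vartheta)$ be the change of parameter, and let $\mathsf D_n=\sqrt N\,\partial_\vartheta\theta\,\Phi_n$. In \eqref{eq:gammaII}, and in $\gamma=\sigma n^{-H}$, the entry $a_n$ of $\Phi_n$ cancels the logarithmic term of $\partial_H\log\gamma$. So in all four cases $\mathsf D_n$ and its inverse are bounded, and
\[
\sqrt N\big(\theta(\vartheta+\Phi_nu)-\theta(\vartheta)\big)=\mathsf D_nu+o(1),\qquad\cJ_n=\mathsf D_n^\top\cI_N\mathsf D_n .
\]
Moreover, $\mathsf D_n$ converges in Models I and III. This proves Theorem~\ref{thm:models}.

Mapping the one-step estimator back to the original parameter gives
\begin{equation}\label{eq:linear}
\Phi_n^{-1}(\widehat\vartheta_n-\vartheta)=\cJ_n^{-1}\Phi_n^\top\dot\ell_n(\vartheta)+o_\PP(1).
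\end{equation}
Then \eqref{eq:eff} follows from Le Cam's third lemma.

It remains to choose $p$ from the data in Model II. We use the first estimator of \cite[Section 4.2]{ST}. It compares the mean squared second differences of block averages of $p_0=\lfloor n^{2/3}\rfloor$ and of $2p_0$ observations. Without noise, their ratio is $4^H+O_\PP(n^{-\delta})$. The noise changes their square roots by $O_\PP(n^{-1/3})$, while these square roots are of order $n^{-H/3}$. So the resulting estimator $\check H$ has error $O_\PP(n^{-\delta})$.

Let $p$ be the largest power of two below $n^{\alpha\check H/(1+\alpha\check H)}$. With probability tending to one, $p$ is one of three deterministic values of order $n/r_n$. For these values, \eqref{eq:gammaII} lies in a fixed compact interval when $\vartheta$ ranges over a compact set. The expansion \eqref{eq:linear} holds for each of them, and its right-hand side does not depend on $p$. It therefore holds for the random choice too. This completes the proof of Theorem~\ref{thm:eff}. \qed

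\end{document}
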